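# Finite graphs of every symmetry type, with alternating automorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every uniform tree lattice is the lift of the full automorphism group of a finite graph. That automorphism group can be taken to be Alt(n) for every sufficiently large n. The results prove the lifting conjecture of Potočnik and Spiga, and the conjecture of Džambić–Jones and Conder on alternating quotients of amalgams. They also determine the vertex stabilisers of half-arc-transitive graphs in every valency.

## 1. Introduction

A graph is *half-arc-transitive* if its full automorphism group is transitive on vertices and edges but not on arcs. Bouwer [Bo] constructed such graphs in every even valency greater than 2, and Conder and Žitnik [CZ] determined which members of his family are half-arc-transitive. Here, as with other kinds of symmetry, it is easy to construct a graph admitting the desired group. The difficulty is to exclude further automorphisms. We solve this problem for all symmetry types at once.

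Let $T$ be a locally finite tree with all valencies at least 2, other than a line. Let $G\le \operatorname{Aut}T$ have finite vertex stabilisers and finitely many orbits. Such a group is a *uniform tree lattice*. Call $N\le G$ *admissible* if it is normal, has finite index, and acts freely on vertices and edges. The group $G$ is finitely generated and has admissible subgroups [Se]. For admissible $N$, the finite graph $Y_N=N\backslash T$ satisfies
$$G/N\ \le\ \operatorname{Aut}Y_N=N_{\operatorname{Aut}T}(N)/N .$$
Call $N$ *exact* if $\operatorname{Aut}Y_N=G/N$.

Every finite connected graph of minimum valency at least 2 that is not a cycle, together with any group of automorphisms, has the form $(Y_N,G/N)$. The lattice $G$ records the symmetry type: the orbits, the stabilisers and their local actions.

**Theorem 1.** *Let $G\le\operatorname{Aut}T$ be a uniform tree lattice, and let $\gamma\ge3$.*

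*(a) For every admissible $F$ and every prime $p$, there is an exact $N\le F$ such that $F/N$ is a $p$-group and $Y_N$ has girth at least $\gamma$.*

*(b) For every sufficiently large $n$, there is an exact $N$ such that $\operatorname{Aut}Y_N=G/N\cong\operatorname{Alt}(n)$ and $Y_N$ has girth at least $\gamma$.*

*(c) Up to isomorphism, there are $x^{\Theta(\log x)}$ graphs $Y_N$ with $N$ exact, girth at least $\gamma$ and order at most $x$.*

**Corollary 2** (the conjecture of [PS]). *Let $\Gamma$ be a finite connected graph with Betti number at least 2 such that $\operatorname{Aut}\Gamma$ acts faithfully on $H_1(\Gamma;\mathbb Z)$. For every $A\le\operatorname{Aut}\Gamma$ there is a finite connected regular cover whose full automorphism group is the lift of $A$. The covering group can be chosen to be a $p$-group, for any prime $p$.*

The assumption on the Betti number is tacit in [PS]. Betti number 0 is trivial. Betti number 1 must be excluded, because the reflection of a triangle with a pendant edge lifts to every connected cover.

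**Corollary 3** (the conjecture of [DJ, C2]). *Let $A,B$ be finite groups with a common subgroup $C$, where $|A:C|\ge2$ and $|B:C|\ge3$. Let $K$ be the largest subgroup of $C$ normal in both. For all large $n$ there is an epimorphism $A*_CB\to\operatorname{Alt}(n)$ whose kernel meets each of $A$ and $B$ in $K$. Moreover, every finitely generated virtually free group that is not virtually cyclic maps onto all but finitely many alternating groups.*

**Corollary 4.** *For $k\ge2$ and a finite group $H$, the following are equivalent.*

1. *$H$ is the vertex stabiliser of a finite connected half-arc-transitive graph of valency $2k$.*
2. *There are a subgroup $A$ of index $k$ in $H$ and a monomorphism $\phi:A\to H$ such that no nontrivial $K\trianglelefteq H$ satisfies $K\le A$ and $\phi(K)=K$.*
3. *For all large $n$ there is a graph as in (1) with full automorphism group $\operatorname{Alt}(n)$.*

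*When these hold, there are $x^{\Theta(\log x)}$ graphs as in (1) of order at most $x$.*

### Previous results

**Covers.** Potočnik and Spiga [PS] showed that one can prescribe which automorphisms of $\Gamma$ lift. They controlled the full group of the cover for arc-transitive $A$ when the local action forces a bound on vertex stabilisers. This includes 2-arc-transitive groups and graphs of prime valency. No such bound holds for half-arc-transitive groups. Spiga and Xia [SX] constructed half-arc-transitive covers for a class of tetravalent graphs.

**Stabilisers.** Marušič and Nedela [MN] raised the stabiliser problem in valency 4. After partial results [SX, X, XZZ], Zhou [Z] solved it: the stabilisers are the nontrivial concentric groups. Thus the case $k=2$ of (1)⇔(2) in Corollary 4 is due to Zhou.

**Alternating quotients.** These were known for free products of finite groups [LS], for Fuchsian groups [E], and for particular amalgams [DJ, C2].

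**Enumeration.** Potočnik, Spiga and Verret [PSV] obtained growth $x^{\Theta(\log x)}$ for Cayley graphs of fixed valency, and for cubic graphs with certain prescribed symmetry types.

To my knowledge, all three parts of Theorem 1 are new for general $G$.

### Method and external results

As in [CZ], we detect symmetry by counting the shortest cycles through a path. The difference is that we prescribe these cycles. We first find a line $L$ such that $G$ is the full stabiliser of the family $GL$. We then construct finite quotients of $T$ whose shortest cycles are exactly the images of these lines.

Line patterns were studied in [CM], and closures of tree actions in [BEW]. Our use of graph products is inspired by special cube complexes [HW]. Joining permutation representations and isolating a cycle of prime length is an idea of Higman and Conder [C1, E]. The counting argument adapts [PSV].

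Besides Bass–Serre theory and Dirichlet's theorem, we use the following.

* **Green** [Gr]; see also [BF]. A word representing 1 in a graph product can be reduced to the empty word by merging adjacent syllables from the same vertex group, deleting trivial syllables, and interchanging adjacent syllables from adjacent vertex groups. Graph products of finite groups are residually finite, and graph products of finite $p$-groups are residually $p$.
* **Jordan.** A primitive group of degree $n$ containing a cycle of prime length at most $n-3$ contains $\operatorname{Alt}(n)$.

Part (c) also uses three further results.

* **Baumslag–Pride** [BP]. A group with a finite presentation having at least two more generators than relators has a finite-index subgroup mapping onto the free group of rank 2.
* **Witt's formula**; see [BK]. The $i$-th factor of the lower exponent-$q$ central series of the free group of rank 2 has dimension $\Theta(2^i/i)$.
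* **Lubotzky** [Lu]. There are $x^{O(d\log x)}$ groups with $d$ generators and order at most $x$.

The classification of finite simple groups enters only through Lubotzky's bound.

## 2. Lines and cycles

Subdividing every edge of $T$ changes neither $\operatorname{Aut}T$ nor the admissible and exact subgroups. It doubles girths and multiplies orders by a constant. We therefore assume that **$G$ inverts no edge**.

Groups act on the left. A *dart* is an oriented edge, and $\bar d$ is the reverse of $d$. We write $[v,v']$ for the path from $v$ to $v'$ in $T$, and put $\|g\|=\min_v d(v,gv)$. An admissible $F$ is isomorphic to $\pi_1(Y_F)$ and is free of rank at least 2. The girth of $Y_F$ is the least $\|g\|$ with $1\ne g\in F$.

**Lemma 2.1.** *Let $z$ be a nonempty cyclically reduced closed walk in $Y_F$, and let $k\ge1$. There is a closed walk $\beta$ such that $z\beta z$ is reduced and $\beta$ contains every reduced walk of length $k$.*

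*Proof.* It suffices to show that every dart can be reached from every other by a reduced walk. The non-backtracking random walk on darts is doubly stochastic, so reachability is an equivalence relation. At a vertex of valency at least 3, all incoming and outgoing darts are equivalent. Following the paths of 2-valent vertices between such vertices shows that there is only one class. ∎

**Lemma 2.2.** *There is a $k$ with the following property. If $h\in\operatorname{Aut}T$ agrees with some element of $G$ on each path of length at most $k$, then $h\in G$.*

*Proof.* Call a path *rigid* if its pointwise stabiliser in $G$ is trivial. Among paths beginning with a given dart, choose one whose stabiliser has least order. That stabiliser fixes every extension of the path, hence a half-tree, hence balls of arbitrarily large radius. So it is trivial. There are finitely many orbits of darts, so there is an $R$ such that every dart begins a rigid path of length at most $R$.

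Put $k=2R+2$. For a rigid path $\alpha$ of length between 1 and $R+1$, let $g_\alpha$ be the unique element of $G$ agreeing with $h$ on $\alpha$. If $\alpha,\alpha'$ leave a vertex $v$ by different darts, their union is a path of length at most $k$, so $g_\alpha=g_{\alpha'}$. Since $v$ has valency at least 2, all such paths starting at $v$ give the same element $g_v$.

Let $v'$ be adjacent to $v$. Take a rigid path of length at most $R$ starting at $v'$ and avoiding $v$. Prefixing the edge $vv'$ shows that $g_v=g_{v'}$. Thus $g_v$ is independent of $v$ and equals $h$. ∎

A line is *periodic* if it is the axis of a nonidentity element of an admissible subgroup. Its stabiliser in any admissible subgroup is infinite cyclic. A *pattern* is a union of finitely many $G$-orbits of periodic lines.

For each pattern there are integers $\mu,\lambda\ge1$ such that

* each edge lies on at most $\mu$ lines of the pattern;
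* two distinct lines of the pattern share at most $\lambda$ edges.

Indeed, an edge lies on only finitely many lines of each orbit. Hence there are finitely many orbits of pairs of lines that meet. Finally, distinct periodic lines share no ray: otherwise the commutator of their translations would fix a vertex, so the translations would commute and have the same axis.

**Lemma 2.3.** *There is a periodic line $L$, containing a translate of every edge, such that the stabiliser of $GL$ in $\operatorname{Aut}T$ is $G$.*

*Proof.* Fix an admissible $F$ and a nonempty cyclically reduced closed walk $z$ in $Y_F$. Let $\mathcal A$ be the $G$-orbit of a lift of $z^\infty$. Only finitely many lines of $\mathcal A$ pass through a given vertex, so some path lies on none of them. Take $k$ as in Lemma 2.2 and at least the length of this path. Take $\beta$ as in Lemma 2.1, and put $R=|\beta|$. For large $j$, let $L$ be a lift of
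$$(\beta z^{j}\beta z^{2j}\beta z^{3j})^\infty .$$
It consists of $\beta$-segments, which lie on no line of $\mathcal A$, alternating with $z$-segments, each of which lies on such a line. Call a subpath of $L$ of length $R$ a *window*.

Let $P$ be a $\beta$-segment. If $P\subset gL$, then the window $g^{-1}P$ is not contained in a $z$-segment. There are at most $6R$ such windows in each period, and each arises from at most $2\max_v|G_v|$ elements $g$. Hence $P$ lies on at most $\theta=12R\max_v|G_v|$ lines of $GL$. This bound is independent of $j$.

Now let $P$ be a window inside a $z$-segment. Let $t\in F$ translate by $|z|$ along the lift of $z^\infty$ extending this segment. The number of $i$ for which $t^iP$ lies in the segment tends to infinity with $j$. The corresponding lines $t^{-i}L$ contain $P$, and they are distinct because $L$ is not the axis of $t$. So for large $j$, the window $P$ lies on more than $\theta$ lines of $GL$. Call a window with this property *heavy*.

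It follows that each period has exactly three maximal sequences of more than $R$ consecutive heavy windows. Their sizes differ from $j|z|$, $2j|z|$ and $3j|z|$ by less than $R$, so they are distinct for large $j$. An isometry of $L$ preserving heaviness must therefore be a translation by a multiple of the period. Such a translation is induced by an element of $F$.

Suppose that $h$ preserves $GL$, and write $hL=gL$. Then $g^{-1}h$ preserves $L$ and heaviness, so $h$ agrees on $L$ with an element of $G$. Applying this to $hg'$ for $g'\in G$ gives the same conclusion on every line $g'L$. Every path of length at most $k$ lies on such a line, so $h\in G$ by Lemma 2.2. ∎

**Fix this line $L$.** Say that an admissible $N$ *detects* $L$ if every nonidentity element of $N$ of least translation length has its axis in $GL$.

**Lemma 2.4.** *If $N$ detects $L$, then $N$ is exact. If $N$ and $N'$ both detect $L$ and $Y_N\cong Y_{N'}$, then $N=N'$.*

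*Proof.* The axes of the shortest elements form a nonempty $G$-invariant subset of $GL$, hence all of $GL$. An isomorphism $Y_N\to Y_{N'}$ lifts to some $h\in\operatorname{Aut}T$ with $hNh^{-1}=N'$. This $h$ preserves $GL$, so it lies in $G$. Both assertions follow. ∎

Let $\mathcal L$ be a pattern. An admissible $F$ *embeds* $\mathcal L$ if $Y_F$ is simple and $\operatorname{Stab}_F(J)\backslash J\to Y_F$ is injective for every $J\in\mathcal L$. The images are the *pattern cycles*. Each edge lies on at most $\mu$ of them.

Call $F$ *tidy* for $\mathcal L$ if, in addition, all pattern cycles have length at least $7\lambda\mu$, and any two have connected or empty intersection. A connected intersection of distinct pattern cycles lifts to $T$, so it is a path with at most $\lambda$ edges.

Write $F^{(m)}=F^m[F,F]$.

**Lemma 2.5.** *Let $F$ be admissible and $\mathcal L$ a pattern.*

*(i) For a prime $p$, put $F_0=F$ and $F_{i+1}=F_i^{(p)}$. The girth of $Y_{F_i}$ tends to infinity, and $F_i$ embeds $\mathcal L$ for large $i$. If a line has stabiliser $\langle g\rangle$ in $F$ with $g\notin F_1$, then its stabiliser in $F_i$ is $\langle g^{p^i}\rangle$.*

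*(ii) Suppose that $F$ embeds $\mathcal L$, and let $m\ge2$. Let $F'\le F^{(m)}$ be admissible and contain $g^m$ whenever $g\in F$ stabilises a line of $\mathcal L$. Then $F'$ embeds $\mathcal L$, the lengths of the pattern cycles are multiplied by $m$, and any two pattern cycles in $Y_{F'}$ have connected or empty intersection.*

*(iii) Suppose that $F$ embeds $\mathcal L$ and the girth of $Y_F$ is sufficiently large in terms of $G$ and $\mathcal L$. Let $K\trianglelefteq G$ be generated by the stabilisers in $F$ of the lines of $\mathcal L$. Then $F/K$ has a finite presentation with at least two more generators than relators.*

*Proof.* (i) Free groups are residually $p$, so $\bigcap F_i=1$. Only finitely many conjugacy classes of $F$ have translation length below a given bound. This proves the girth assertion.

Let $J\in\mathcal L$ have stabiliser $\langle g\rangle$ in $F$, and let $I$ be a finite set of representatives for the $\langle g\rangle$-orbits on its vertices. There are finitely many $f\in F\setminus\langle g\rangle$ with $fI\cap I\ne\emptyset$, and none commutes with $g$. For large $i$, none commutes with $g$ modulo $F_i$. If $f'\in F_i$ maps a vertex of $J$ into $J$, then some $g^af'g^b$ maps a vertex of $I$ into $I$. This element commutes with $g$ modulo $F_i$, so $f'\in\langle g\rangle$. As there are finitely many orbits of lines, $F_i$ embeds $\mathcal L$ for large $i$.

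Finally, the images of $F_{i+1}$ and $F_{i+2}$ in the free abelian group $A=F_i^{\rm ab}$ are $pA$ and $p^2A$. Hence $f\in F_i\setminus F_{i+1}$ implies $f^p\in F_{i+1}\setminus F_{i+2}$, and the last assertion follows by induction.

(ii) A cycle has order exactly $m$ in $H_1(Y_F;\mathbb Z/m)$. So the components of the preimage of a pattern cycle are cycles covering it $m$ times. These are the pattern cycles of $Y_{F'}$.

Let two distinct ones, $\hat Z_1$ and $\hat Z_2$, share vertices $\hat x$ and $\hat y$, with images $x$ and $y$. The images $Z_1,Z_2$ of the cycles are distinct. Join $\hat x$ to $\hat y$ in $\hat Z_i$, and let $\alpha_i$ be the projected walk. Since $F'\le F^{(m)}$, the walks $\alpha_1,\alpha_2$ define the same 1-chain modulo $m$. This chain is supported on the forest $Z_1\cap Z_2$ and has boundary $y-x$. It is therefore the chain of a path $\delta$ from $x$ to $y$ in that forest. Each $\alpha_i\delta^{-1}$ winds around $Z_i$ a multiple of $m$ times. Thus the lift of $\delta$ at $\hat x$ ends at $\hat y$ and lies in $\hat Z_1\cap\hat Z_2$.

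(iii) If $Y_F$ has $E$ edges, then $F$ has rank $1+\varepsilon E$, where $\varepsilon>0$ is independent of $F$. One relator for each pattern cycle suffices. There are at most $\mu E/\mathrm{girth}(Y_F)$ pattern cycles, which is less than $\varepsilon E$ for large girth. ∎

## 3. Prescribing the shortest cycles

Let $F$ be tidy for $\mathcal L$. Put $Y=Y_F$, and let $\ell$ be the least length of a pattern cycle. Call two distinct edges *linked* if they lie on a common pattern cycle.

For $s\ge2$, let $W=W(Y,s)$ be the group generated by the darts of $Y$, subject to
$$\bar d=d^{-1},\qquad d^s=1,\qquad dd'=d'd\quad\text{when the edges of $d$ and $d'$ are linked.}$$
This is a graph product of cyclic groups of order $s$, and $G$ acts on it by automorphisms. The *label* of a walk in $Y$, or of a lift of it to $T$, is the product of its darts in $W$. A pattern cycle traversed $s$ times has trivial label.

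**Proposition 3.1.** *Let $c$ be a nonempty cyclically reduced closed walk in $Y$ with trivial label and length at most $s\ell$. Then $c$ is a pattern cycle of length $\ell$ traversed $s$ times.*

*Proof.* **Stars.** For an edge $e$, let $S(e)$ be the union of the pattern cycles through $e$. Divide each such cycle into a *near part*, consisting of the $2\lambda+1$ edges centred at $e$, and the complementary *far part*.

Two of these cycles meet in a path containing $e$ in the interior of their near parts. So the near parts form a tree. The far parts are disjoint paths of length at least $\ell-2\lambda-1\ge\ell/2$. Each joins the two components obtained by deleting $e$ from that tree. A reduced walk in $S(e)-e$ cannot traverse the same far part twice without traversing another in between. Consequently, a nonempty reduced walk $\delta$ in $S(e)-e$ whose endpoints are ends of $e$ satisfies one of the following:

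* **(S1)** $\delta$ and $e$ form a pattern cycle, so $|\delta|\ge\ell-1$.
* **(S2)** $\delta$ traverses the far parts of two different cycles, so $|\delta|\ge\ell$.

If $\delta$ is closed, then (S2) holds.

**Blocks.** By Green's theorem, the word $c$ can be reduced to the empty word by interchanging adjacent letters with linked edges and deleting subwords $d\bar d$ and $d^s$. Fix such a reduction. The deletions partition the positions of $c$ into *blocks*. A block is either an opposite pair or a set of $s$ equal darts.

If two blocks interleave in the cyclic order, their edges are linked. Indeed, a letter of one must be interchanged with a letter of the other before either can be deleted.

A *gap* is the open cyclic interval between cyclically consecutive members of a block. Gaps are nonempty, because $Y$ is simple and $c$ is cyclically reduced. Consider a gap that is minimal under inclusion, belonging to a block with edge $e$. It contains no two letters of one block. Each of its letters therefore belongs to a block interleaving with the given one. So the gap is a walk in $S(e)-e$, and (S1) or (S2) applies.

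In particular, every gap has at least $\ell-1$ letters. A gap with exactly $\ell-1$ letters is minimal and satisfies (S1).

**Case 1: some block consists of $s$ equal darts $d$.** Its $s$ gaps give $|c|\ge s\ell$, so each has exactly $\ell-1$ letters. After a rotation, $c=Z_1\cdots Z_s$, where each $Z_i$ is a pattern cycle of length $\ell$ starting with $d$. An edge in the far part of $Z_1$ is traversed once, always in the same direction, for each $i$ with $Z_i=Z_1$. Abelianising $W$ shows that the number of these indices is divisible by $s$. Hence $c=Z_1^s$.

**Case 2: every block is an opposite pair.** We derive a contradiction. Regard $c$ as a linear word, in which each letter has a partner.

A *run* is a subword that is a path in a pattern cycle. Its edges are distinct, so the partners of its letters lie outside it. Between any two partners there is a minimal gap. This gap is a closed walk, so by (S2):

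(∗) *Between any two partners there are runs of length at least $\ell-2\lambda-1$ on two different pattern cycles.*

Put $b=\lambda\mu+1$. A *bundle* is a set of $b$ letters in one run whose partners all lie on the same side of that run. Its *span* is the smallest interval containing these letters and their partners. Any $2b-1$ letters of a run contain a bundle. Since $\ell\ge7\lambda\mu$, we have $\ell-3\lambda-1\ge2b-1$, so bundles exist.

Choose a bundle with shortest span $I$, in a run $R$ on a cycle $Z$. By symmetry, assume its partners lie to the right. Apply (∗) to the leftmost of these partners and its mate. This gives a run $R'$ between them, of length at least $\ell-2\lambda-1$, on a cycle other than $Z$. At least $2b-1$ letters of $R'$ have edges outside $Z$. These letters lie to the right of $R$ and to the left of all $b$ partners.

Suppose one of these letters, with edge $f$, has its partner outside $I$. Its block then interleaves with all $b$ blocks of the bundle, so $f$ is linked to $b$ distinct edges of $Z$. But $f$ lies on at most $\mu$ pattern cycles, each sharing at most $\lambda$ edges with $Z$. This is impossible, since $b>\lambda\mu$.

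All these letters therefore have their partners in $I$. Neither they nor their partners are endpoints of $I$, since the endpoints belong to blocks of the original bundle. So they contain a bundle with shorter span, a contradiction. ∎

### Proof of Theorem 1(a)

Take $\mathcal L=GL$. By Lemma 2.5(i) and (ii), we may replace $F$ by an admissible subgroup of $p$-power index that is tidy and has quotient of arbitrarily large girth. Let $w$ generate $\operatorname{Stab}_F(L)$, so that $\ell=\|w\|$.

The finitely generated group $W=W(Y_F,p)$ is residually $p$. It therefore has a characteristic subgroup $W_0$ of $p$-power index containing no nonidentity element of word length at most $p\ell$. For a vertex $v$ of $T$, the label of $[v,fv]$ defines a homomorphism $F\to W$. Let $N$ be the preimage of $W_0$.

Changing $v$ conjugates this homomorphism, so $N$ is independent of $v$. Since $W_0$ is $G$-invariant, $N\trianglelefteq G$. Also $F/N$ is a finite $p$-group, and $w^p\in N$.

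Let $1\ne g\in N$ with $\|g\|\le p\ell$, and take $v$ on its axis. The label of $[v,gv]$ is trivial by the choice of $W_0$. By Proposition 3.1, the axis lies in $GL$. Thus $N$ detects $L$, and is exact by Lemma 2.4. ∎

### Proof of Theorem 1(c)

The order of $Y_N$ is a fixed multiple of $|G:N|$. If $G$ has $d$ generators, then it has at most $x^d$ homomorphisms to a given group of order at most $x$. The upper bound follows from Lubotzky's theorem.

For the lower bound, take $F$ and $w$ as in the preceding proof, with large girth. Write $N_0$ for the subgroup constructed there. Every admissible $N$ with $w^p\in N\le N_0$ detects $L$. By Lemma 2.4, it suffices to count these subgroups.

By Lemma 2.5(iii) and Baumslag–Pride, some finite-index subgroup of $F$ contains all $G$-conjugates of $w$ and has an epimorphism to the free group $\Psi$ of rank 2 that kills them. Intersect this subgroup with $N_0$ and take its core $E$ in $G$. Then $E$ is admissible and $w^p\in E\le N_0$. The image of $E$ has finite index in $\Psi$, and so itself maps onto $\Psi$. We obtain an epimorphism $\theta:E\to\Psi$ killing all $G$-conjugates of $w^p$.

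Put $t=|G:E|$ and choose a prime $q\nmid t$. Let $\Psi_i$ be the lower exponent-$q$ central series, and put $d_i=\dim\Psi_i/\Psi_{i+1}$. Let $E_i$ be the core in $G$ of $\theta^{-1}(\Psi_i)$. Then $w^p\in E_i$, and
$$|G:E_{i+1}|\le t\,q^{t(d_1+\cdots+d_i)}.$$

The quotient $V_i=E_i/E_{i+1}$ is an $\mathbb F_q[G/E]$-module. The group $E_i$ contains the $i$-th term of the lower exponent-$q$ central series of $E$, which maps onto $\Psi_i$. Hence $\dim V_i\ge d_i$.

By Maschke's theorem $V_i$ is semisimple, and the dimensions of the distinct simple modules sum to at most $t$. Some simple module therefore has multiplicity $\nu\ge d_i/t$. So $V_i$ has at least $q^{\lfloor\nu^2/4\rfloor}$ submodules, each giving a subgroup $N$ of the required kind.

Choose the largest $i$ for which the displayed bound is at most $x$. Since $d_i=\Theta(2^i/i)$, we have $d_i=\Theta(\log x)$. This gives $x^{\Omega(\log x)}$ subgroups of index at most $x$. ∎

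## 4. Joining permutation representations

Fix an edge $e=oo'$ of $T$, and put $C=G_e$. Call the edges in $Ge$, and their images in quotients, *special*. Let $\chi(g)$ be $(-1)^c$, where $c$ is the number of special edges in $[o,go]$.

Let $\rho:G\to\operatorname{Sym}(\Lambda)$ be a finite action. Let $\tau$ be an involution of $\Lambda$ commuting with $\rho(C)$. Put $\tau_{he}=\rho(h)\tau\rho(h)^{-1}$, and put $\tau_f=1$ for nonspecial edges $f$. If $[v,v']$ has edges $f_1,\dots,f_c$ in order, put $\tau[v,v']=\tau_{f_1}\cdots\tau_{f_c}$. Define
$$\rho^\tau(g)=\tau[o,go]\,\rho(g).$$

The special edges of the graph $Q(\Lambda)=G\backslash(T\times\Lambda)$ correspond to the $C$-orbits on $\Lambda$. Form $Q^\tau(\Lambda)$ by exchanging the ends over $o'$ of the edges corresponding to $O$ and $\tau O$, for each such pair of orbits.

**Lemma 4.1.**

*(i) $\rho^\tau$ is an action, and it agrees with $\rho$ on $G_o$.*

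*(ii) For every vertex $v$, the permutation $\rho^\tau(g)$ is conjugate to $\tau[v,gv]\rho(g)$.*

*(iii) If $\tau$ consists of $b$ transpositions, then $\operatorname{sgn}\rho^\tau=\chi^b\operatorname{sgn}\rho$.*

*(iv) $\rho^\tau$ is transitive if and only if $Q^\tau(\Lambda)$ is connected.*

*Proof.* Form a graph on $V(T)\times\Lambda$ by joining $(v,y)$ to $(v',\tau_fy)$ for every edge $f=vv'$. Its components are copies of $T$, indexed by their vertices $(o,y)$. The diagonal action of $G$ preserves this graph. It induces $\rho^\tau$ on the components and has quotient $Q^\tau(\Lambda)$. This proves (i) and (iv). Indexing the components by their vertices over $v$ proves (ii). Part (iii) follows from the definition. ∎

## 5. Proof of Theorem 1(b)

We join copies of one large $G$-set, which controls the shortest cycles, to copies of three small $G$-sets. Two of the small sets adjust the degree. The third produces a cycle of prime length. All choices in Steps 1–3 are independent of $n$.

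### Step 1. The small pieces

Choose an admissible $F_0$ of index greater than every $|G_v|$. Choose $e=oo'$ so that its image in $Y_{F_0}$ lies on a cycle, and use the notation of Section 4.

Let $\Sigma_0=\{\sigma_0\}$ be the trivial $G$-set. Let $\Sigma_1=G/F_0C$, with marked point $\sigma_1=F_0C$, and put $a=|\Sigma_1|>1$. The graph $Q(\Sigma_1)=C\backslash Y_{F_0}$ stays connected when the edge corresponding to $\sigma_1$, namely the image of $e$, is deleted.

Apply Lemma 4.1 to $\Sigma_1\sqcup\Sigma_0$ and the transposition $(\sigma_1\,\sigma_0)$. This gives a transitive $G$-set $\Sigma_2$ of size $a+1$ with a $C$-fixed point, which we mark and call $\sigma_2$. Its sign character is
$$\operatorname{sgn}_{\Sigma_2}=\chi\operatorname{sgn}_{\Sigma_1}.\tag{1}$$

### Step 2. A second line

Fix a finite generating set $X$ of $G$. Choose $k\ge1$ so large that:

* **(K1)** $d(o,yo)\le k$ for all $y\in X$.
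* **(K2)** For each $i\in\{1,2\}$, some path of length at most $k$ contains $e$ and an edge $he$ with $h\sigma_i\ne\sigma_i$.
* **(K3)** $C$ acts faithfully on the special edges in the ball of radius $k$ about $o$.

Condition (K3) can be met because $C$ is finite and every half-tree contains a special edge.

Choose an admissible $F_1$ that acts trivially on $\Sigma_1$ and $\Sigma_2$, embeds $GL$, and has quotient of girth greater than $\max(\gamma,2k+1)$. Let $z$ be the image cycle of $L$ in $Y_{F_1}$, and take $\beta$ as in Lemma 2.1.

Choose $j\ge2$ with $j|z|\ge|\beta|$ such that $\beta z^j$ is nonzero in homology modulo 2. One of any two consecutive values of $j$ has the latter property. The walk $\beta z^j$ is not a proper power, because it contains an edge absent from $z^j$, and $z^j$ occupies at least half its length. Let $L'$ be a lift of $(\beta z^j)^\infty$. It contains a translate of every path of length at most $k$.

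Put $\mathcal L=GL\cup GL'$. Lemma 2.5(i), with $p=2$, gives an admissible $F_2\le F_1$ embedding $\mathcal L$. We take its girth to be at least $7\lambda\mu$ and large enough for Lemma 2.5(iii). The periods of $L$ and $L'$ have been multiplied by the same power of 2. Hence the cycles from $GL'$ are longer than those from $GL$, and contain more special edges.

Let $t$ be the number of special edges on a cycle from $GL'$ in $Y_{F_2}$. By Dirichlet's theorem, choose $m\ge2$ such that
$$r=mt+1\ \text{ is prime},\qquad s=(r-1)!>|C|+1.$$
Put $F_3=F_2^{(m)}$. Let $w$ and $u$ generate the stabilisers of $L$ and $L'$ in $F_3$, and put $\ell=\|w\|$. Then $k<\ell<\|u\|$. A period of $u$ contains $r-1$ special edges, and a period of $w$ contains fewer.

Let $K$ be the normal closure of $u,w$ in $G$. By Lemma 2.5(iii), $F_3/K$ has infinite abelianisation. So the admissible subgroups $KF_3^{(i)}$ have unbounded index. By Lemma 2.5(ii), they are all tidy for $\mathcal L$.

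Choose one of them, $F$, of very large index, and put $Y=Y_F$. Let $B$ be the ball of radius $\|u\|$ about the image of $o$ in $Y$. The $G$-orbits on vertices of $Y$ grow with the index, whereas balls of fixed radius have bounded size. We can therefore ensure:

(†) *Every path of length at most $s\ell$ in $T$ has a $G$-translate whose image in $Y$ avoids $B$.*

### Step 3. The large piece

Let $D\subset B$ be the union of the pattern cycles through the image of $e$. It is $C$-invariant. Let $W'$ be the quotient of $W=W(Y,s)$ obtained by killing the darts of $D$. The group $W'$ is the graph product on the remaining edges, and is a retract of $W$. Thus a walk avoiding $D$ has trivial label in $W'$ only if it has trivial label in $W$.

Choose a characteristic finite-index subgroup $W_0'$ of $W'$ containing no nonidentity element of word length at most $s\ell$. Let $H$ be the kernel of the homomorphism $F\to W'/W_0'$ given by the label of $[o,fo]$. It is normalised by both $F$ and $C$. Put
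$$\Omega=G/HC,\qquad x=HC\in\Omega,\qquad \Phi=Fx .$$
Sending $hx$ to the image of $he$ defines a $G$-map from $\Omega$ onto the special edges of $Y$. Its fibres are the sets $h\Phi$. We need four properties.

**(P1)** *The elements $u^s$ and $w^s$ act trivially on $\Omega$.*

All their conjugates have trivial label, and so lie in $H$.

**(P2)** *If $g$ is conjugate to $u^{\pm1}$ or $w^{\pm1}$, and $he$ lies on its axis, then $g$ fixes $h\Phi$ pointwise.*

The axis of $h^{-1}gh$ passes through $e$ and projects into $D$. So $h^{-1}gh\in H$. Since $H\trianglelefteq F$, the group $H$ fixes $\Phi$ pointwise.

**(P3)** *The set $\Phi$ contains three distinct $C$-orbits $\{x\},O_1,O_2$.*

By (†), some pattern cycle of length $\ell$ avoids $D$. Its label has order $s$ in $W'$, and hence in $W'/W_0'$. So $|\Phi|=|F:H|\ge s>|C|+1$.

**(P4)** *The graph $Q(\Omega)$ stays connected when all edges corresponding to $C$-orbits in $\Phi$ are deleted.*

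We have $Q(\Omega)=C\backslash(H\backslash T)$. The edges in question come from the edges of $H\backslash T$ above the image of $e$ in $Y$. A pattern cycle through that image lifts to disjoint cycles in $H\backslash T$, each containing exactly one of these edges. Deleting one edge from each of these cycles preserves connectedness.

### Step 4. An even transitive action of degree $n$

Every sufficiently large $n$ can be written as
$$n=M|\Omega|+1+2a|\Omega|+b,$$
where $M$ is even, $M\ge2|\Omega|+3$, and $0\le b<2|\Omega|$. Let $\Lambda$ be the disjoint union of $M$ copies of $\Omega$, one copy of $\Sigma_0$, $2|\Omega|-b$ copies of $\Sigma_1$, and $b$ copies of $\Sigma_2$. Then $|\Lambda|=n$. Write $\rho$ for the action on $\Lambda$.

Define $\tau$ as the product of the following disjoint transpositions.

1. For $1\le i<M$, interchange corresponding points in copies $i$ and $i+1$ of $\Omega$. Use the points of $O_1$ when $i$ is odd, and those of $O_2$ when $i$ is even.
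2. Interchange the marked point of each small piece with $x$ in a copy of $\Omega$. Use a different copy for each piece.
3. If necessary, interchange the points $x$ in two copies not used in item 2, so that the total number of transpositions is congruent to $b$ modulo 2.

Then $\tau$ commutes with $\rho(C)$. By (1), $\operatorname{sgn}\rho=\chi^b$. So Lemma 4.1(iii) gives $\rho^\tau(G)\le\operatorname{Alt}(\Lambda)$.

In $Q^\tau(\Lambda)$, the vertices of each copy of $Q(\Omega)$ remain connected, by (P4). Consecutive copies are joined. After deleting the marked edge of a small piece, each remaining component contains an end of that edge, and both ends are now joined to a copy of $Q(\Omega)$. Thus $Q^\tau(\Lambda)$ is connected, and $\rho^\tau$ is transitive.

### Step 5. The cycles of $u$ and $w$

Let $g$ be a conjugate of $u^{\pm1}$ or $w^{\pm1}$ whose axis contains $o$. Both kinds exist. Let $h_1e,\dots,h_ce$ be the special edges of $[o,go]$, in order. Then $c=r-1$ in the first case, and $c<r-1$ in the second. These edges have distinct images in $Y$, so the sets $h_i\Phi$ are disjoint.

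Let $U$ be the union of all small pieces and all copies of the sets $h_i\Phi$. By (P2), and since $g\in F_1$, the permutation $\rho(g)$ fixes $U$ pointwise. The permutation $\tau[o,go]$ is supported on $U$. So $\rho^\tau(g)$ agrees with $\rho(g)$ outside $U$, where its cycle lengths divide $s$ by (P1).

On $U$, items 1 and 3 in the definition of $\tau$ contribute disjoint transpositions. A small piece $\Sigma$ with marked point $\sigma$ contributes
$$(h_1x\ \ h_1\sigma)(h_2x\ \ h_2\sigma)\cdots(h_cx\ \ h_c\sigma),$$
with $x$ in the appropriate copy of $\Omega$. The points $h_ix$ are distinct. This product therefore has one cycle for each $\sigma'\in\Sigma$, of length
$$1+|\{i:h_i\sigma=\sigma'\}|.\tag{2}$$
All these contributions have disjoint supports.

For a conjugate of $w^{\pm1}$, the lengths (2) are less than $r$, and so divide $s$. Hence
$$\rho^\tau(w^s)=1.\tag{3}$$

Now let $g$ be conjugate to $u^{\pm1}$. Its axis contains translates of the paths in (K2), and $g$ acts trivially on the small pieces under $\rho$. So for $\Sigma=\Sigma_1$ or $\Sigma_2$, the points $h_i\sigma$ are not all equal, and the lengths (2) are again less than $r$. The single piece $\Sigma_0$ contributes a cycle of length $r$. Since $r\nmid s$, the permutation $\rho^\tau(g^s)$ is an $r$-cycle. Its support is
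$$\Delta_g=\{\sigma_0,h_1x,\dots,h_{r-1}x\},$$
with $x$ in the copy joined to $\Sigma_0$. Each $\tau_{h_ie}$ preserves $\Delta_g$.

### Step 6. The image is alternating

Consider a $\rho^\tau(G)$-invariant partition of $\Lambda$ into blocks of size greater than 1. Let $P$ be the block containing $\sigma_0$. An $r$-cycle cannot move a block, since it would then move $r$ blocks and at least $2r$ points. Thus every $\Delta_g$ lies in $P$.

Let $y\in X$. By (K1) and the construction of $L'$, there is a conjugate $g$ of $u^{\pm1}$ with axis through $o$ such that $[o,yo]$ is an initial segment of $[o,go]$. Then
$$\rho^\tau(y)\sigma_0=\tau[o,yo]\sigma_0\in\Delta_g\subset P .$$
So every generator preserves $P$, and transitivity gives $P=\Lambda$.

The action is therefore primitive. It is even and contains an $r$-cycle. For $n\ge r+3$, Jordan's theorem gives $\rho^\tau(G)=\operatorname{Alt}(n)$.

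### Step 7. The kernel is exact

Put $N=\ker\rho^\tau$. By (3), $w^s\in N$. Let $1\ne g\in N$ satisfy $\|g\|\le s\ell$, allowing $\|g\|=0$. Choose $v$ with $d(v,gv)=\|g\|$. By (†), after conjugating we may assume that the image of $[v,gv]$ avoids $B$.

Lemma 4.1(ii) gives $\rho(g)=\tau[v,gv]^{-1}$. In a copy of $\Omega$, the right side moves only points lying above edges in the image of $[v,gv]$. Hence $\rho(g)$ fixes every point of $\Omega$ lying above a special edge of $B$.

In particular, $g$ fixes $x$, so $g=hc$ with $h\in H$ and $c\in C$. Also $g$ fixes every special edge of $B$. Since $h$ acts trivially on $Y$, the element $c$ fixes these edges too. The ball of radius $k$ about $o$ embeds in $B$, so (K3) gives $c=1$.

Thus $g\in H\le F$. The path $[v,gv]$ projects to a nonempty cyclically reduced closed walk of length at most $s\ell$. Its label in $W'$ is conjugate to that of $[o,go]$, so it lies in $W_0'$ and is trivial. Since the walk avoids $D$, its label in $W$ is trivial as well.

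By Proposition 3.1, this walk traverses a pattern cycle of length $\ell$ exactly $s$ times. The pattern cycles of length $\ell$ are those from $GL$. So $\|g\|=s\ell$, and the axis of $g$ belongs to $GL$.

It follows that $N$ acts freely and detects $L$, and that $Y_N$ has girth $s\ell\ge\gamma$. By Lemma 2.4,
$$\operatorname{Aut}Y_N=G/N\cong\operatorname{Alt}(n).\qquad∎$$

## 6. Consequences

**Proof of Corollary 2.** Obtain $\Gamma_0$ from $\Gamma$ by repeatedly deleting leaves. An automorphism acting trivially on $\Gamma_0$ acts trivially on homology, and so is the identity. Hence $A$ embeds in $\operatorname{Aut}\Gamma_0$, and the rooted trees attached to the vertices of $\Gamma_0$ have no nontrivial automorphisms.

Let $T$ be the universal cover of $\Gamma_0$, let $F$ be its covering group, and let $G$ be the lift of $A$. Take $N$ from Theorem 1(a). Reattaching the rooted trees extends $Y_N\to\Gamma_0$ to a regular cover $\tilde\Gamma\to\Gamma$ with group $F/N$, along which $A$ lifts. Restriction embeds $\operatorname{Aut}\tilde\Gamma$ in $\operatorname{Aut}Y_N=G/N$. So the lift of $A$ is the full automorphism group. ∎

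**Proof of Corollary 3.** The group $(A*_CB)/K$ is a uniform lattice on the Bass–Serre tree. Apply Theorem 1(b), noting that $N$ meets vertex stabilisers trivially.

A finitely generated virtually free group acts on a locally finite tree with finite stabilisers and finitely many orbits [KPS]. If the group is not virtually cyclic, its minimal invariant subtree has no leaves and is not a line. Apply Theorem 1(b) to the group induced on that subtree. ∎

**Proof of Corollary 4.** Clearly (3) implies (1).

Assume (1), and orient the edges by one of the two orbits on arcs. Choose arcs $v_0\to v\to v_1$ and an automorphism $g$ taking the first to the second. Identify $H$ with the stabiliser of $v$, let $A=H_{v_0}$, and let $\phi$ be conjugation by $g$. Then $|H:A|=k$. By connectedness, $H$ and $g$ generate the full automorphism group. A subgroup $K\le A$ that is normal in $H$ and satisfies $\phi(K)=K$ is normal in this vertex-transitive group. Since it fixes $v$, it is trivial. This proves (2).

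Assume (2), and let
$$G=\langle H,g\mid gag^{-1}=\phi(a)\text{ for }a\in A\rangle .$$
Its Bass–Serre tree is $2k$-valent. The action is transitive on vertices and edges, preserves an orientation, and has vertex stabiliser $H$. It is faithful by (2). For exact $N$ with $Y_N$ simple, the graph $Y_N$ is therefore half-arc-transitive with stabiliser $H$. Theorem 1(b) gives (3).

Every graph in (1) arises in this way from one of the finitely many pairs $(A,\phi)$. So Theorem 1(c) gives the count. ∎

We record two further applications.

**Local actions.** Let $P$ be a transitive permutation group of finite degree $d\ge3$, with point stabiliser $P_1$. The group $P*_{P_1}(P_1\times C_2)$ acts faithfully and arc-transitively on the $d$-valent tree, with local action $P$. By Theorem 1(b), for all large $n$ there is a connected arc-transitive graph with local action $P$ and full automorphism group $\operatorname{Alt}(n)$. Caprace asked whether some 2-transitive local action occurs for only finitely many simple groups (see [C2]). The answer is negative in every degree at least 3.

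**Graphical regular representations.** Apply Theorem 1(c) to the free product of $d\ge3$ groups of order 2, acting on its Cayley tree. Together with the upper bound for Cayley graphs in [PSV], this shows that there are $x^{\Theta(\log x)}$ connected $d$-valent graphical regular representations of order at most $x$. This growth rate was proved for $d=3$ and conjectured for larger $d$ in [PSV]. We do not obtain the dependence of the constants on $d$ conjectured there.

## References

[BEW] C. Banks, M. Elder, G. Willis, *Simple groups of automorphisms of trees determined by their actions on finite subtrees*, arXiv:1312.2311.

[BF] F. Berlai, M. Ferov, *Residual properties of graph products of groups*, J. Group Theory 19 (2016).

[BK] R. Bryant, L. Kovács, *Lie representations and groups of prime power order*, J. London Math. Soc. 17 (1978).

[Bo] I. Z. Bouwer, *Vertex and edge transitive, but not 1-transitive, graphs*, Canad. Math. Bull. 13 (1970).

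[BP] B. Baumslag, S. Pride, *Groups with two more generators than relators*, J. London Math. Soc. 17 (1978).

[C1] M. Conder, *Generators for alternating and symmetric groups*, J. London Math. Soc. 22 (1980).

[C2] M. Conder, *Simple group actions on arc-transitive graphs with prescribed transitive local action*, 2017 MATRIX Annals, Springer, 2019; and *Local actions in arc-transitive graphs*, lecture, Koper, 2018.

[CM] C. Cashen, N. Macura, *Line patterns in free groups*, Geom. Topol. 15 (2011).

[CZ] M. Conder, A. Žitnik, *Half-arc-transitive graphs of arbitrary even valency greater than 2*, European J. Combin. 54 (2016).

[DJ] A. Džambić, G. A. Jones, *p-adic Hurwitz groups*, J. Algebra 379 (2013).

[E] B. Everitt, *Alternating quotients of Fuchsian groups*, J. Algebra 223 (2000).

[Gr] E. R. Green, *Graph products of groups*, PhD thesis, University of Leeds, 1990.

[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

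[KPS] A. Karrass, A. Pietrowski, D. Solitar, *Finite and infinite cyclic extensions of free groups*, J. Austral. Math. Soc. 16 (1973).

[LS] M. Liebeck, A. Shalev, *Residual properties of free products of finite groups*, J. Algebra 268 (2003).

[Lu] A. Lubotzky, *Enumerating boundedly generated finite groups*, J. Algebra 238 (2001).

[MN] D. Marušič, R. Nedela, *On the point stabilizers of transitive permutation groups with non-self-paired suborbits of length 2*, J. Group Theory 4 (2001).

[PS] P. Potočnik, P. Spiga, *Lifting a prescribed group of automorphisms of graphs*, arXiv:1801.02340.

[PSV] P. Potočnik, P. Spiga, G. Verret, *Asymptotic enumeration of vertex-transitive graphs of fixed valency*, J. Combin. Theory Ser. B 122 (2017), arXiv:1210.5736.

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[SX] P. Spiga, B. Xia, *Constructing infinitely many half-arc-transitive covers of tetravalent graphs*, arXiv:1912.10695.

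[X] B. Xia, *Tetravalent half-arc-transitive graphs with unbounded nonabelian vertex stabilizers*, arXiv:1908.09361.

[XZZ] B. Xia, Z. Zhang, S. Zhou, *Determining the vertex stabilizers of 4-valent half-arc-transitive graphs*, arXiv:2502.12763.

[Z] J.-X. Zhou, *On tetravalent half-arc-transitive graphs*, arXiv:2508.21336.
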